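\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Mod}{\operatorname{Mod}}

\title[Homogeneous Loewner spaces]{Homogeneous Loewner spaces and roughly transitive graphs of fractional growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A graph is \emph{roughly transitive} if any vertex can be moved to any other by a quasi-isometry whose constants do not depend on the vertices. Benjamini asked whether there is such a graph which is not quasi-isometric to a space with a transitive group of isometries. We show that there is, even among graphs of polynomial growth. For every real $Q>2$ we construct a roughly transitive graph in which balls of radius $r$ have about $r^Q$ vertices. Thus the theorems of Gromov and Trofimov on polynomial growth do not extend to roughly transitive graphs.

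The same construction gives, for every $Q>2$, a compact geodesic $Q$-Loewner space which is uniformly bi-Lipschitz homogeneous and is not a manifold. The range of $Q$ is sharp: for $1<Q<2$, no compact $Q$-Loewner space is even quasisymmetrically homogeneous.

The examples are limits of triangulated surfaces. They come from a substitution rule, of the kind used by Cheeger and Eriksson-Bique to build Loewner carpets, which commutes with the flip of an edge.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns geodesic spaces which look the same from every point, up to a bounded distortion of distances. If no distortion is allowed, such spaces are very restricted. A vertex-transitive graph of polynomial growth has an integer growth exponent. A compact geodesic space of finite dimension with a transitive isometry group is a manifold. Both facts rest on the solution of Hilbert's fifth problem, applied to a locally compact group of isometries. A family of maps of bounded distortion need not generate a locally compact group, and it has been an open question whether the conclusions survive.

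Here we show that they do not; see Theorems \ref{thm:graph} and \ref{thm:loewner}. Our examples are explicit and satisfy a Poincar\'e inequality. We begin with the background, and state the results in Subsections \ref{ss:examples} and \ref{ss:rigid}.

\subsection{Roughly transitive graphs}
We identify a connected graph with its vertex set, equipped with the path metric.

\begin{definition}
A graph $G$ is \emph{roughly transitive} if there is a constant $C$ such that for all $x,y\in G$ some $(C,C)$-quasi-isometry $G\to G$ takes $x$ to $y$.
\end{definition}

This notion was introduced by Elek and Tardos \cite{ET}. Every graph quasi-isometric to a space with a transitive isometry group is roughly transitive. Benjamini asked whether there are any other infinite examples \cite{Ben}. The transitive graphs shown by Eskin, Fisher and Whyte \cite{EFW} not to be quasi-isometric to Cayley graphs do not answer this, since they are themselves homogeneous.

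The case of polynomial growth is of particular interest. By the theorems of Gromov \cite{Gr} and Trofimov \cite{Tr}, a vertex-transitive graph of polynomial growth is quasi-isometric to a nilpotent group, so its balls grow like $r^d$ for an integer $d$. Some consequences of this structure have been proved for roughly transitive graphs by other means; see the work of Candellero and Teixeira on percolation \cite{CT}. Benjamini, Finucane and Tessera \cite{BFT} proved that finite vertex-transitive graphs whose size is polynomial in their diameter have tori as scaling limits. For roughly transitive graphs they showed that the limit is a circle, provided the exponent of the polynomial is close enough to $1$.

\subsection{Bi-Lipschitz homogeneous spaces}
\begin{definition}
A metric space $X$ is \emph{uniformly bi-Lipschitz homogeneous} if there is a constant $L$ such that for all $x,y\in X$ some $L$-bi-Lipschitz bijection $X\to X$ takes $x$ to $y$.
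\end{definition}

Snowflaking a homogeneous metric gives examples of fractional dimension, but these contain no rectifiable curves. For geodesic spaces, Montgomery--Zippin \cite{MZ} and Berestovski\u\i{} \cite{Ber} showed that isometric homogeneity, local compactness and finite dimension force a sub-Finsler manifold. Le Donne studied the extension of this theorem to bi-Lipschitz maps. He obtained it, up to local bi-Lipschitz equivalence, when the space is a homogeneous manifold of a Lie group and the maps come from that group \cite{LD1}. He also proved that bi-Lipschitz homogeneous geodesic surfaces are locally doubling \cite{LD2}. See \cite{FL} for related characterization problems.

\subsection{Loewner spaces}
A complete metric measure space satisfies a \emph{$(1,p)$-Poincar\'e inequality} if there are constants $C,\lambda$ such that for every Lipschitz function $f$ and every ball $B$ of radius $r$,
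\begin{equation}\label{eq:PI}
\frac1{\mu(B)}\int_B|f-f_B|\,d\mu\le Cr\Big(\frac1{\mu(\lambda B)}\int_{\lambda B}(\Lip f)^p\,d\mu\Big)^{1/p}.
\end{equation}
Here $f_B$ is the mean of $f$ on $B$ and $\Lip f$ is the pointwise Lipschitz constant. The case $p=1$ is the strongest.

\begin{definition}
Let $Q>1$. A complete space is \emph{$Q$-Loewner} if it is Ahlfors $Q$-regular, that is, $\mu(B(x,r))\asymp r^Q$ for $r\le\diam X$, and it satisfies a $(1,Q)$-Poincar\'e inequality.
\end{definition}

These spaces were introduced by Heinonen and Koskela \cite{HK}. Examples of fractional dimension were found by Bourdon--Pajot \cite{BP} and Laakso \cite{La}, and later in \cite{CK,KS,CE}. Eriksson-Bique and Le Donne \cite{EL} recently gave examples on manifolds. To our knowledge, no geodesic space of non-integer Hausdorff dimension was known to be uniformly bi-Lipschitz homogeneous, with or without a Poincar\'e inequality.

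\subsection{Homogeneous examples in every dimension above two}\label{ss:examples}

\begin{theorem}\label{thm:graph}
For every real $Q>2$ there is an infinite connected graph $G$ of bounded degree with the following properties.
\begin{itemize}
\item[1)] $G$ is uniformly bi-Lipschitz homogeneous. In particular, it is roughly transitive.
\item[2)] $|B(x,r)|\asymp r^Q$ for all $x\in G$ and $r\ge1$.
\item[3)] If $Q$ is not an integer, then $G$ is not quasi-isometric to any metric space whose isometry group has a coarsely dense orbit.
\end{itemize}
\end{theorem}

This answers Benjamini's question. The continuous counterpart is as follows.

\begin{theorem}\label{thm:loewner}
For every real $Q>2$ there is a compact geodesic space $X$ with the following properties.
\begin{itemize}
\item[1)] $X$ is uniformly bi-Lipschitz homogeneous.
\item[2)] $X$ is Ahlfors $Q$-regular and satisfies a $(1,1)$-Poincar\'e inequality.
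\item[3)] The \v Cech cohomology $\check H^1(X;\Q)$ is infinite dimensional. In particular, $X$ is not a manifold, and no metric inducing its topology has a transitive isometry group.
\end{itemize}
\end{theorem}

The approximating graphs show that the torus theorem of \cite{BFT} fails under rough transitivity.

\begin{corollary}\label{cor:finite}
For every $Q\in(2,3]$ there are finite graphs $G_n$ of degree at most $18$, roughly transitive with a common constant, such that $|G_n|\asymp(\diam G_n)^Q\to\infty$ and no subsequence of the spaces $G_n/\diam G_n$ converges to a manifold.
\end{corollary}

\subsection{Rigidity below dimension two}\label{ss:rigid}

\begin{theorem}\label{thm:rigid}
If $X$ is a compact $Q$-Loewner space with $1<Q<2$, then the quasisymmetric homeomorphisms of $X$ do not act transitively.
\end{theorem}

A flat torus provides an example with $Q=2$. Hence, for $Q>1$, a compact uniformly bi-Lipschitz homogeneous $Q$-Loewner space exists if and only if $Q\ge2$.

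\begin{remark}
Two questions are not settled here. We do not know whether a roughly transitive graph can have growth $r^Q$ for some $Q\in(1,2)$. Nor do we know whether a uniformly bi-Lipschitz homogeneous geodesic \emph{manifold} must be locally bi-Lipschitz to a sub-Riemannian one.
\end{remark}

\subsection{Substitution rules and flips}
The method resembles the construction of thin Loewner carpets by Cheeger and Eriksson-Bique \cite{CE}, which builds on the inverse systems of Cheeger and Kleiner \cite{CK}. There one subdivides, takes several copies, and joins the copies at new vertices. In \cite{CE} the joining is arranged to keep every stage in a prescribed topological class, namely planar graphs, without losing the Poincar\'e inequality. The dimension is then tuned by alternating between rules, a device we also use.

We keep every stage in the class of closed surfaces. Our rule subdivides each triangle and replaces it by three copies, joined at the midpoints of the edges. A surface has no distinguished points, and any two of its triangulations with the same vertices differ by flips. The new observation is that our rule commutes with flips. Consequently a flip at one level distorts all later levels by the factor $\sqrt3$, however many levels there are. We surround two given points by nested discs and match the regions between consecutive discs by boundedly many flips. These regions do not overlap, so the distortion does not accumulate.

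Inverse systems of higher dimensional complexes with Poincar\'e inequalities appear in \cite[\S11]{CK}, and our proof of that inequality is the telescoping argument of \cite{CK}. Topologically homogeneous inverse limits of manifolds were constructed by Jakobsche \cite{Ja}. Theorem \ref{thm:rigid} is deduced from a second result of \cite{CE}, the rigidity theorem attributed there to Kleiner.

\subsection{Overview of the remainder of the paper}
In Section \ref{sec:rules} we define the rules and show that they commute with flips.

In Section \ref{sec:systems} we iterate them and prove the volume estimate and the Poincar\'e inequality.

In Section \ref{sec:homog} we prove that the resulting surfaces are uniformly homogeneous.

In Section \ref{sec:limits} we pass to limits and prove Theorems \ref{thm:graph} and \ref{thm:loewner} and Corollary \ref{cor:finite}.

In Section \ref{sec:rigid} we prove Theorem \ref{thm:rigid}.

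\subsection{Notation and conventions}
We write $A\lesssim B$ if $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. The implied constants are absolute in Sections \ref{sec:rules}--\ref{sec:homog}. They may depend on $Q$ in Section \ref{sec:limits} and on the space in Section \ref{sec:rigid}. Balls are open.

\section{Substitution rules which commute with flips}\label{sec:rules}

In this section we define two rules, $R_1$ and $R_3$. The main result is Proposition \ref{prop:match}, which turns a homeomorphism between two small complexes into bi-Lipschitz maps between all their descendants. Quadrilaterals are used only in its proof.

\subsection{Complexes}
\begin{definition}
A \emph{complex} $K$ is a finite set of oriented triangles and quadrilaterals, called faces, together with a family of disjoint pairs of sides. It is \emph{triangular} if all faces are triangles.
\end{definition}

The orientation of a face directs its sides. Gluing paired sides by direction-reversing affine maps produces a compact oriented surface $|K|$. Its boundary is formed by the set $\partial K$ of unpaired sides. Two sides of the same face may be paired. The \emph{vertices} are the images of the corners, and the \emph{degree} of a vertex is the number of corners at it. We call $K$ connected if $|K|$ is connected. A \emph{subcomplex} is a set of faces with the pairs they inherit.

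In a triangular complex all faces will be equilateral, with a common side length. This defines lengths and areas on $|K|$.

\subsection{The rules}
Let $m\in\{1,3\}$. The complex $R_mK$ is defined as follows, with labels in $\Z/m$.

\begin{enumerate}
\item[(R1)] Number the corners of a triangle $0,1,2$ in positive order. Join the midpoints of its sides, to get three corner triangles and a central one. Take $m$ copies of this subdivided triangle, indexed by $a\in\Z/m$. In copy $a$, give the triangle at corner $i$ the label $a+i$.
\item[(R2)] Number the corners of a quadrilateral by $\Z/4$ in positive order, and cut it into four quarters. Take $m$ copies $(i,a)$ of the quarter at corner $i$, where $a\in\Z/m$ is the label. Pair the side of $(i,a)$ facing quarter $i+1$ with the side of $(i+1,a+1)$ facing quarter $i$.
\item[(R3)] Each side $\sigma$ now has $2m$ descendants $(\sigma,-,a)$ and $(\sigma,+,a)$. These are the initial and terminal halves of $\sigma$ in the faces with label $a$. If $\sigma$ is paired with $\sigma'$, pair $(\sigma,\mp,a)$ with $(\sigma',\pm,a)$.
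\end{enumerate}

Since $3=0$ in $\Z/m$, the label in (R1) increases by one from each corner to the next, including from corner $2$ to corner $0$. So neither (R1) nor (R2) depends on which corner is called $0$. The rule $R_1$ is ordinary subdivision. Both rules halve the side length.

If $E$ is a subcomplex of $K$, then $R_mE$ is the subcomplex of $R_mK$ formed by the faces coming from $E$. A bijection $\beta\colon\partial K\to\partial K'$ induces the bijection $R_m\beta\colon(\sigma,\pm,a)\mapsto(\beta\sigma,\pm,a)$ of boundary sides. A \emph{word} $W$ is a finite, possibly empty, composition of rules, and $WK$ and $W\beta$ are defined by iteration.

For a triangular complex $T$, let $\pi\colon|R_mT|\to|T|$ send each face isometrically to the triangle of which it is a copy.

\begin{lemma}\label{lem:branch}
Let $T$ be a triangular complex.
\begin{itemize}
\item[1)] Under $\pi\colon|R_3T|\to|T|$, the midpoint of a paired side has a single preimage, which is a vertex of degree $18$. Every other point has three preimages. The preimages of a vertex $v$ have the same degree as $v$.
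\item[2)] If $T$ is connected and has at least one pair of sides, then the same holds for $R_mT$.
\end{itemize}
\end{lemma}

\begin{proof}
By (R3), the corner triangles at $v$ with a given label are glued to each other just as the corners of $T$ at $v$ are. This gives three vertices over $v$, of the same degree.

Let $\sigma$ be a side of $t$, paired with the side $\sigma'$ of $t'$. Walk around the midpoint, starting from $(\sigma,-,a)$. Three triangles in one copy of $t$ lead to $(\sigma,+,a+1)$, which is paired with $(\sigma',-,a+1)$. Three triangles in one copy of $t'$ lead to $(\sigma',+,a+2)$, which is paired with $(\sigma,-,a+2)$. Since $2$ generates $\Z/3$, the walk closes after visiting all $18$ corners over the midpoint. The remaining points clearly have three preimages. This proves 1).

The walk also shows that the three copies of $t$ lie in one component. If $T$ is connected, every copy of every face is linked by paired sides to some copy of $t$. This proves 2), the case $m=1$ being trivial.
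\end{proof}

Thus, if $|T|$ is closed, $\pi\colon|R_3T|\to|T|$ is a threefold covering branched over the midpoints of the edges.

\subsection{Flips}
We say that a triangular complex $T$ \emph{triangulates} a complex $K$ if it is obtained by cutting each quadrilateral of $K$ along one of its diagonals. In that case $\partial T=\partial K$.

\begin{lemma}\label{lem:diag}
If $T$ triangulates $K$, then $R_mT$ triangulates $R_mK$, and boundary sides have the same names in the two complexes.
\end{lemma}

\begin{proof}
It suffices to consider one quadrilateral. As (R2) is invariant under cyclic renumbering, we may assume that the diagonal joins corners $0$ and $2$. The two triangles are $t=(0,1,2)$ and $t'=(2,3,0)$, in positive order. We group the faces of $R_mT$ in twos; see Figure \ref{fig:flip}.
\begin{itemize}
\item For $i=0,2$, the triangles of $t$ and $t'$ at corner $i$ with label $a$ are paired along half of the diagonal, by (R3). Call their union $(i,a)$.
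\item For $i=1,3$, let $(i,a)$ be the union of the triangle at corner $i$ with label $a$ and the central triangle of the same copy.
\end{itemize}
Each $(i,a)$ is a copy of the quarter at corner $i$, cut along a diagonal. By (R1), the copy of $t$ with labels $a,a+1,a+2$ joins $(0,a)$ to $(1,a+1)$, and joins $(1,a+1)$ to $(2,a+2)$. The copy of $t'$ with these labels joins $(2,a)$ to $(3,a+1)$, and joins $(3,a+1)$ to $(0,a+2)$. These are exactly the pairs in (R2). Finally, the outer half-sides of $(i,a)$ have label $a$ in both complexes.
\end{proof}

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=1.15]
\foreach \s in {0,3.4,6.8}{
\draw (\s,0) rectangle ++(2,2);
\draw (\s+1,0)--++(0,2);
\draw (\s,1)--++(2,0);
\node[below left] at (\s,0) {\scriptsize $0$};
\node[below right] at (\s+2,0) {\scriptsize $1$};
\node[above right] at (\s+2,2) {\scriptsize $2$};
\node[above left] at (\s,2) {\scriptsize $3$};}
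\draw[very thick] (0,0)--(2,2);
\draw (1,0)--(2,1); \draw (0,1)--(1,2);
\draw[very thick] (8.8,0)--(6.8,2);
\draw (7.8,0)--(6.8,1); \draw (8.8,1)--(7.8,2);
\draw[->,thick] (4.15,0.5)--(4.65,0.5);
\draw[->,thick] (4.9,0.75)--(4.9,1.25);
\draw[->,thick] (4.65,1.5)--(4.15,1.5);
\draw[->,thick] (3.9,1.25)--(3.9,0.75);
\end{tikzpicture}
\caption{Either diagonal leads to the same gluing of quarters. Following an arrow increases the label by one.}\label{fig:flip}
\end{figure}

A \emph{flip} of a triangular complex merges two distinct faces along a pair of sides, and cuts the resulting quadrilateral along its other diagonal. It does not affect the boundary sides. We need the following classical result; see \cite{Ha} or \cite[Proposition 3.8]{FST}. Loops, multiple edges and self-folded triangles are allowed in it, as they are in our complexes.

\begin{theorem}[Hatcher \cite{Ha}]\label{thm:hatcher}
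Two triangulations of a compact connected oriented surface with the same vertex set are related by a finite sequence of flips, up to an isotopy fixing the vertices and the boundary.
\end{theorem}

\begin{definition}
Let $T,T'$ be triangular complexes with the same side length, and let $\beta\colon\partial T\to\partial T'$ be a bijection. An \emph{$(L,\beta)$-map} is an orientation-preserving, piecewise affine homeomorphism $|T|\to|T'|$ such that:
\begin{itemize}
\item[1)] it is $L$-bi-Lipschitz on each affine piece;
\item[2)] it maps the set of vertices onto the set of vertices;
\item[3)] it maps each $\sigma\in\partial T$ isometrically onto $\beta\sigma$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:match}
For every $M$ there is a constant $L(M)$ with the following property. Let $T,T'$ be connected triangular complexes with the same side length and the same number of faces, at most $M$. Let $\beta\colon\partial T\to\partial T'$ be a bijection. Assume that some orientation-preserving homeomorphism $|T|\to|T'|$ takes each $\sigma\in\partial T$ onto $\beta\sigma$. Then for every word $W$ there is an $(L(M),W\beta)$-map $|WT|\to|WT'|$.
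\end{proposition}

\begin{proof}
\textbf{Step 1.} One flip.

Suppose that $T'$ is a flip of $T$ and $\beta$ is the identity. Then $T$ and $T'$ triangulate the same complex $K$. By Lemma \ref{lem:diag} and induction, $WT$ and $WT'$ both triangulate $WK$. Define a map $|WT|\to|WT'|$ on each face of $WK$. On triangles use the identity. A quadrilateral of $WK$ is, in each of $|WT|$ and $|WT'|$, a rhombus made of two equilateral triangles. On it use the affine map which matches the corners. This map is isometric on the four sides, and it is either an isometry or has singular values $\sqrt3$ and $1/\sqrt3$. The pieces fit together to give a $(\sqrt3,W\beta)$-map.

\smallskip
\noindent\textbf{Step 2.} The general case.

A triangular complex with $F$ faces and $b$ boundary sides has $(3F+b)/2$ edges and $b$ boundary vertices. Since $|T|$ and $|T'|$ have the same Euler characteristic, they have the same number of interior vertices. Their interiors are connected, so we can adjust the given homeomorphism in the interior until it maps vertices onto vertices. By Theorem \ref{thm:hatcher}, finitely many flips turn $T$ into a complex which is isomorphic to $T'$ by an isomorphism inducing $\beta$.

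Up to isomorphism there are only finitely many triples $(T,T',\beta)$ with at most $M$ faces. So the number of flips needed is bounded by some $N(M)$. Composing the maps from Step 1 gives the result, with $L(M)=3^{N(M)/2}$.
\end{proof}

\section{Inverse systems of surfaces yielding Loewner spaces}\label{sec:systems}

In this section we iterate the rules and study the metric and the measure of the limit.

Let $\omega=e^{i\pi/3}$. Let $T_0$ be the triangulation of the torus $\C/20(\Z+\Z\omega)$ by unit equilateral triangles. It has $800$ faces and diameter less than $12$.

\begin{definition}
A sequence $(m_j)_{j\ge1}$ in $\{1,3\}$ is \emph{admissible} if $m_j=1$ whenever $5$ divides $j$.
\end{definition}

Fix an admissible sequence. Put $T_j=R_{m_j}T_{j-1}$, which has side length $2^{-j}$, and let $X_j=|T_j|$ with its path metric $d_j$. Let $b(j)$ be the number of indices $i\le j$ with $m_i=3$, and let $\mu_j$ be $3^{-b(j)}$ times area. We obtain an inverse system
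$$
X_0\longleftarrow X_1\longleftarrow X_2\longleftarrow\cdots
$$
with projections $\pi^J_j\colon X_J\to X_j$ for $J\ge j$. Let $G_j$ be the graph on the vertices of $T_j$ in which two vertices are adjacent if an edge of $T_j$ joins them.

\subsection{Distance and volume estimates}

\begin{lemma}\label{lem:basic}
Let $0\le j\le J$.
\begin{itemize}
\item[1)] $X_j$ is a closed connected surface and all vertices have degree $6$ or $18$. The map $\pi^j_0$ takes faces to faces of the subdivided torus $R_1^jT_0$, and paired sides to paired sides. In particular, no edge of $T_j$ is a loop.
\item[2)] $\pi_j^J$ pushes $\mu_J$ forward to $\mu_j$.
\item[3)] For $x,y\in X_J$ and $\pi=\pi^J_j$,
\begin{equation}\label{eq:dist}
d_j(\pi x,\pi y)\le d_J(x,y)\le d_j(\pi x,\pi y)+4\cdot2^{-j}.
\end{equation}
\item[4)] Fix a vertex $x$ of $T_j$. Extend $d_{G_j}(x,\cdot)$ affinely over each face to a function $g$ on $X_j$. Then $g\le\frac2{\sqrt3}2^jd_j(x,\cdot)$. Hence, on vertices,
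\begin{equation}\label{eq:graph}
2^jd_j\le d_{G_j}\le\tfrac2{\sqrt3}\,2^jd_j .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Assertions 1) and 2) follow by induction from Lemma \ref{lem:branch}.

The projections preserve lengths, which gives the first inequality in 3). For the second, suppose first that $J=j+1$ and $m_{j+1}=3$. Lift a shortest path from $\pi x$ to $\pi y$, starting at $x$. The lift ends at a point $y'$ with $\pi y'=\pi y$. Join $\pi y$ to the midpoint of an edge by a segment of length at most $2^{-j}$, and lift this segment from $y$ and from $y'$. The two lifts end at the same point, by Lemma \ref{lem:branch}. So $d_{j+1}(x,y)\le d_j(\pi x,\pi y)+2\cdot2^{-j}$. If $m_{j+1}=1$ then $\pi$ is an isometry. Summing over the levels gives \eqref{eq:dist}.

For 4), the values of $g$ at the corners of a face are integers which differ by at most one. So the gradient of $g$ has norm at most $\frac2{\sqrt3}2^j$.
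\end{proof}

Let $X$ be the inverse limit of the spaces $X_j$, with projections $p_j\colon X\to X_j$. Give it the metric $d(x,y)=\lim_j d_j(p_jx,p_jy)$ and the inverse limit measure $\mu$. Then \eqref{eq:dist} holds with $(X,d,p_j)$ in place of $(X_J,d_J,\pi)$. Consequently $d$ induces the inverse limit topology, $\diam X<16$, and $X_j\to X$ in the measured Gromov--Hausdorff sense. In particular, $X$ is compact and geodesic.

\begin{remark}\label{rem:trunc}
The surface $X_J$ is itself the limit space of the admissible sequence $m_1,\dots,m_J,1,1,\dots$. So results about $X$ apply to $X_J$, with the same constants.
\end{remark}

\begin{lemma}\label{lem:volume}
If $x\in X$, $j\ge0$ and $2^{-j-1}<r\le2^{-j}$, then $\mu(B(x,r))\asymp4^{-j}3^{-b(j)}$. In particular, $\mu$ is doubling with an absolute constant.
\end{lemma}

\begin{proof}
By \eqref{eq:dist},
$$
p_{j+4}^{-1}\big(B(p_{j+4}x,2^{-j-4})\big)\subset B(x,r)\subset p_j^{-1}\big(B(p_jx,2^{-j})\big).
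$$
A ball of radius $2^{-i}$ in $X_i$ contains the interior of a face. It meets a bounded number of faces, by \eqref{eq:graph} and the bound on degrees. So its measure is comparable to $4^{-i}3^{-b(i)}$. Apply this with $i=j$ and $i=j+4$, and note that $0\le b(j+4)-b(j)\le4$.
\end{proof}

\subsection{The Poincar\'e inequality}

\begin{proposition}\label{prop:PI}
The space $(X,d,\mu)$ satisfies a $(1,1)$-Poincar\'e inequality with absolute constants.
\end{proposition}

\begin{proof}
A $(1,1)$-Poincar\'e inequality passes to measured Gromov--Hausdorff limits of complete spaces with uniform doubling and Poincar\'e constants \cite{Ke}. By Remark \ref{rem:trunc}, we may therefore assume that $m_j=1$ for $j>J$, so that $X=X_J$.

If $E$ is a connected subcomplex of $T_i$ with at most $M$ faces and $u$ is Lipschitz on $X_i$, then
\begin{equation}\label{eq:local}
\inf_{c}\int_E|u-c|\,d\mu_i\le C(M)\,2^{-i}\int_E|\nabla u|\,d\mu_i .
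\end{equation}
This follows by chaining the Euclidean Poincar\'e inequality on the rhombi formed by adjacent faces.

\smallskip
\noindent\textbf{Step 1.} Averaging over fibers.

Let $f$ be Lipschitz on $X$. Put $f_j=f$ for $j\ge J$. For $j<J$, let $f_j(z)$ be the mean of $f_{j+1}$ over the preimages of $z$ in $X_{j+1}$. On each closed triangle of the midpoint subdivision of $T_j$, this is the mean of the restrictions of $f_{j+1}$ to the $m_{j+1}$ copies. So $f_j$ is Lipschitz, and almost everywhere $|\nabla f_j|$ is at most the mean of $|\nabla f_{j+1}|$ over the fiber. By induction, for every Borel set $E\subset X_j$,
\begin{equation}\label{eq:grad}
\int_E|\nabla f_j|\,d\mu_j\le\int_{p_j^{-1}E}|\nabla f|\,d\mu .
\end{equation}

\noindent\textbf{Step 2.} Comparing consecutive levels.

Let $t,t'$ be adjacent faces of $T_j$. By Lemma \ref{lem:branch}, the faces of $T_{j+1}$ over $t\cup t'$ form a connected subcomplex with at most $24$ faces. By \eqref{eq:local} and \eqref{eq:grad}, there is a constant $c$ with
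$$
\int_{p_j^{-1}(t\cup t')}|f_{j+1}\circ p_{j+1}-c|\,d\mu\lesssim2^{-j}\int_{p_j^{-1}(t\cup t')}|\nabla f|\,d\mu .
$$
Averaging over fibers does not increase the $L^1$ norm, so the same bound holds for $f_j\circ p_j-c$. Therefore
\begin{equation}\label{eq:step}
\int_{p_j^{-1}t}|f_{j+1}\circ p_{j+1}-f_j\circ p_j|\,d\mu\lesssim2^{-j}\int_{p_j^{-1}(t\cup t')}|\nabla f|\,d\mu .
\end{equation}

\noindent\textbf{Step 3.} Summation.

Consider a ball $B(x,r)$. If $r>1$, put $i=0$ and $E=T_0$. Otherwise choose $i$ with $2^{-i-1}<r\le2^{-i}$, and let $E$ consist of the faces of $T_i$ which meet $B(p_ix,2^{-i})$. The latter ball is open and connected and contains a vertex. So in both cases $E$ is a connected subcomplex with at least two and at most boundedly many faces. By \eqref{eq:dist},
$$
B(x,r)\subset p_i^{-1}E\subset B(x,16r).
$$
For $j\ge i$, Lemma \ref{lem:branch} shows that each face $t$ of $T_j$ over $E$ has an adjacent face $t'$ over $E$. A face is adjacent to at most three others. Summing \eqref{eq:step} over $t$ and then over $j\ge i$ gives
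$$
\int_{p_i^{-1}E}|f-f_i\circ p_i|\,d\mu\lesssim2^{-i}\int_{p_i^{-1}E}|\nabla f|\,d\mu .
$$
Now apply \eqref{eq:local} and \eqref{eq:grad} to $f_i$ on $E$. We get
$$
\inf_c\int_{B(x,r)}|f-c|\,d\mu\lesssim r\int_{B(x,16r)}|\nabla f|\,d\mu .
$$
Since $\mu$ is doubling and $|\nabla f|\le\Lip f$ almost everywhere, \eqref{eq:PI} follows with $p=1$.
\end{proof}

\section{The approximating surfaces are uniformly homogeneous}\label{sec:homog}

This section contains the proof of the following theorem, on which all the examples depend.

\begin{theorem}\label{thm:homog}
There is an absolute constant $L$ with the following property. Let $(m_j)$ be admissible, let $J$ be divisible by $5$, and let $x,y$ be vertices of $T_J$. Then there is an $L$-bi-Lipschitz homeomorphism $\varphi$ of $X_J$ which permutes the vertices and satisfies $\varphi(x)=y$.
\end{theorem}

\subsection{Standard discs}
The stars of vertices of degree $6$ and $18$ have different areas and perimeters. We remove the difference by attaching a tail to the smaller star.

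\begin{lemma}\label{lem:disc}
Let $j$ be divisible by $5$ and let $w$ be a vertex of $T_j$. There is a subcomplex $D(w)$ of $T_j$ such that:
\begin{itemize}
\item[1)] $|D(w)|$ is a closed disc with $18$ faces and $18$ boundary sides, and the natural map $|D(w)|\to X_j$ is an embedding;
\item[2)] $w$ is its only interior vertex, so $D(w)$ contains all faces at $w$;
\item[3)] every point of $|D(w)|$ is within distance $7\cdot2^{-j}$ of $w$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $w$ has degree $18$, and let $D(w)$ consist of the faces at $w$. Here $j>0$ and $m_j=1$. So $w$ is a vertex of $T_{j-1}$, and its neighbors in $T_j$ are the midpoints of the edges of $T_{j-1}$ at $w$. These $18$ midpoints are distinct, because $T_{j-1}$ has no loops. Hence the closed star of $w$ is an embedded disc, and 1)--3) hold.

Suppose that $w$ has degree $6$. In the triangular lattice $\Z+\Z\omega$, let $P$ be the union of the hexagon of six faces at $0$ and the parallelogram with corners $1,\,7,\,6+\omega,\,\omega$. The parallelogram is a strip of $12$ faces which meets the hexagon only along the side $[1,\omega]$. So $P$ is a disc with $18$ faces and $18$ boundary sides, and $0$ is its only interior vertex. Every point of $P$ is joined to $0$ by a segment in $P$ of length at most $7$.

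Scale $P$ by $2^{-j}$ and place it in $R_1^jT_0$, with $0$ at $\pi_0^j(w)$. It is embedded there, since $\diam P=8<20$. The six faces at $w$ project isomorphically onto the hexagon. Starting from these, lift the faces of the strip one at a time, each across the side it shares with its predecessor. This is possible by Lemma \ref{lem:basic}, 1). The result is a continuous map $s\colon P\to X_j$ with $\pi_0^j\circ s=\mathrm{id}$. Hence $s$ is injective, and we take $D(w)=s(P)$.
\end{proof}

Fix $J$ divisible by $5$, and put $I=\{0,5,\dots,J\}$. Let $x$ be a vertex of $T_J$ and put $x_j=\pi_j^J(x)$. For $j\in I$, choose a face of $T_j$ containing $x_j$, and a vertex $w_j$ of it whose barycentric coordinate at $x_j$ is at least $1/3$. In particular, $w_J=x$. Put $D_j=D(w_j)$.

Define subcomplexes $E_j\subset T_j$ by $E_0=T_0$ and
$$
E_j=W_jD_{j-5},\qquad W_j=R_{m_j}\cdots R_{m_{j-4}},\qquad j\in I\setminus\{0\}.
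$$

\begin{lemma}\label{lem:nested}
For $j\in I$, the surface $|E_j|$ is connected, and $|D_j|$ is an embedded disc in its interior.
\end{lemma}

\begin{proof}
This is clear for $j=0$, so let $j\ge5$. Connectedness follows from Lemma \ref{lem:branch}.

Let $\lambda$ be the function on $X_{j-5}$ which is affine on faces, equal to $1$ at $w_{j-5}$, and equal to $0$ at the other vertices. It is $\frac2{\sqrt3}2^{j-5}$-Lipschitz and $\lambda(x_{j-5})\ge1/3$. Every point $z\in|D_j|$ is within $8\cdot2^{-j}$ of $x_j$. Hence
$$
\lambda(\pi^j_{j-5}z)\ge\frac13-\frac2{\sqrt3}\cdot\frac8{32}>0 .
$$
So $|D_j|$ lies over the open star of $w_{j-5}$, which is in the interior of $|D_{j-5}|$. At a point lying over this open star, all faces of $T_j$ belong to $E_j$. Thus the natural map $|E_j|\to X_j$ identifies the preimage of the open star with an open subset of the interior of $|E_j|$. The lemma now follows from Lemma \ref{lem:disc}.
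\end{proof}

\subsection{Proof of Theorem \ref{thm:homog}}
Construct $D_j,E_j$ from $x$ as above, and $D'_j,E'_j$ from $y$. Put $M=18\cdot12^5$ and let $L=L(M)$ be the constant of Proposition \ref{prop:match}. The complexes $E_j$ and $E_j'$ have the same number of faces, which is at most $M$.

\smallskip
\noindent\textbf{Step 1.} Decomposing the surface.

Let $A_j$ be the subcomplex of faces of $E_j$ which are not in $D_j$. By Lemma \ref{lem:nested}, $|A_j|$ is obtained from $|E_j|$ by removing an open disc whose closure is in the interior. So it is connected. Its boundary sides are of two kinds. The \emph{outer} sides are those of $\partial E_j$, and there are none if $j=0$. The \emph{inner} sides are the $18$ sides paired in $T_j$ with those of $\partial D_j$.

Let $V_j=R_{m_J}\cdots R_{m_{j+1}}$, with $V_J$ the empty word. We have $T_J=V_0E_0$, and $V_{j-5}D_{j-5}=V_jE_j$ for $j\ge5$. Hence the faces of $T_J$ are partitioned into the subcomplexes
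\begin{equation}\label{eq:pieces}
V_0A_0,\quad V_5A_5,\quad\dots,\quad V_JA_J,\quad D_J .
\end{equation}
The only pairs of sides joining different pieces are the descendants of the pairs between $\partial D_j$ and the inner sides of $A_j$, for $j\in I$. They join consecutive pieces of \eqref{eq:pieces}. Define $A'_j$ in the same way from $y$.

\smallskip
\noindent\textbf{Step 2.} Matching the pieces.

For each $j\in I$, choose a bijection $\beta_j\colon\partial D_j\to\partial D_j'$ preserving the cyclic order. It is induced by an orientation-preserving homeomorphism of the two discs. Define $\gamma_j\colon\partial A_j\to\partial A_j'$ as follows. On outer sides, $\gamma_j=W_j\beta_{j-5}$. The inner side paired with $\sigma\in\partial D_j$ is sent to the inner side paired with $\beta_j\sigma$.

We claim that $\gamma_j$ is induced by an orientation-preserving homeomorphism $|A_j|\to|A_j'|$. First, there is an orientation-preserving homeomorphism $\psi\colon|E_j|\to|E'_j|$ which agrees with $\gamma_j$ on the outer sides. For $j=0$ take the identity. For $j\ge5$ apply Proposition \ref{prop:match} to $D_{j-5}$, $D'_{j-5}$ and the word $W_j$.

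Now $\psi(|D_j|)$ and $|D_j'|$ are closed discs in the interior of the connected surface $|E_j'|$. Any orientation-preserving homeomorphism between two such discs extends to a homeomorphism of the surface which fixes its boundary. After composing $\psi$ with such an extension, we may assume that $\psi$ takes $|D_j|$ to $|D_j'|$ and induces $\beta_j$. The restriction of $\psi$ to $|A_j|$ proves the claim.

The complexes $A_j$ and $A'_j$ have the same number of faces. So Proposition \ref{prop:match} gives an $(L,V_j\gamma_j)$-map
$$
\varphi_j\colon|V_jA_j|\to|V_jA'_j|,\qquad j\in I .
$$
It also gives an $(L,\beta_J)$-map $\varphi_*\colon|D_J|\to|D'_J|$. Each of these two discs has a single interior vertex, so $\varphi_*(x)=y$.

\smallskip
\noindent\textbf{Step 3.} Gluing.

Let $\sigma\in\partial D_j$ be paired with the inner side $\tau$ of $A_j$. The map $\varphi_j$ sends each descendant of $\tau$ in $T_J$ to the descendant of $\gamma_j\tau$ with the same signs and labels. The map on the next piece of \eqref{eq:pieces} sends each descendant of $\sigma$ to the descendant of $\beta_j\sigma$ with the same signs and labels. The sides $\gamma_j\tau$ and $\beta_j\sigma$ are paired, and the pairing of descendants in (R3) depends only on signs and labels. So the maps take paired sides to paired sides. They are isometric on these sides and preserve their directions. The same holds for the inverse maps.

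The surface $X_J$ is obtained from the pieces by gluing these sides. Hence the maps $\varphi_j$ and $\varphi_*$ define a piecewise affine homeomorphism $\varphi$ of $X_J$, which permutes the vertices and takes $x$ to $y$. It is $L$-bi-Lipschitz on each of its finitely many affine pieces. Distances in $X_J$ are infima of lengths of piecewise linear paths, so $\varphi$ is $L$-bi-Lipschitz. \qed

\section{Homogeneous Loewner spaces and roughly transitive graphs}\label{sec:limits}

In this section we choose the sequence of rules and take two limits of the surfaces. Keeping the diameter bounded gives Theorem \ref{thm:loewner}. Keeping the side length fixed gives Theorem \ref{thm:graph}.

\subsection{Prescribing the dimension}
Let $2<Q\le3$ and put
$$
\kappa=\frac{5(Q-2)}{4\log_23}\in(0,1).
$$
For $n\ge1$, let $(m_{5n-4},\dots,m_{5n})$ be $(3,3,3,3,1)$ if $\lfloor n\kappa\rfloor>\lfloor(n-1)\kappa\rfloor$, and $(1,1,1,1,1)$ otherwise. This sequence is admissible and $b(5n)=4\lfloor n\kappa\rfloor$. Hence
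\begin{equation}\label{eq:Q}
4^{-j}3^{-b(j)}\asymp2^{-jQ}\qquad(j\ge0).
\end{equation}

\subsection{Isometrically homogeneous spaces}
We will use two known results. Both are recalled, in the setting of isometries, in \cite{LD3}.

\begin{theorem}[Montgomery--Zippin {\cite[\S6.3]{MZ}}]\label{thm:MZ}
Let $Z$ be a connected, locally connected, locally compact metric space of finite topological dimension. Suppose that a second countable locally compact group $H$ acts continuously, effectively and transitively on $Z$. Then $H$ is a Lie group and $Z$ is a manifold.
\end{theorem}

This is often stated for groups with a compact group of components. The general case follows because $H$ has an open subgroup of that kind, whose orbits are open and hence equal to $Z$.

\begin{theorem}[Berestovski\u\i{} \cite{Ber}, Mitchell \cite{Mi}]\label{thm:BM}
An invariant geodesic metric inducing the topology of a homogeneous manifold of a Lie group is the sub-Finsler metric of an invariant bracket-generating distribution. In particular, its Hausdorff dimension is an integer.
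\end{theorem}

\begin{lemma}\label{lem:integer}
Let $G$ be a connected graph with $|B(x,r)|\asymp r^Q$ for all $x$ and all $r\ge1$. If $G$ is quasi-isometric to a metric space $Z$ whose isometry group has a coarsely dense orbit, then $Q$ is an integer.
\end{lemma}

\begin{proof}
Fix $o\in G$. The spaces $(G,d_G/n,o)$, with $n^{-Q}$ times counting measure, converge along a subsequence to a proper geodesic space $Y$ which is Ahlfors $Q$-regular. Let $Z_\infty$ be an ultralimit of the spaces $(Z,d_Z/n)$ along this subsequence, based at the image of $o$. The quasi-isometry induces a bi-Lipschitz homeomorphism $Y\to Z_\infty$. Ultralimits of isometries of $Z$ act transitively on $Z_\infty$.

Since $Z_\infty$ is bi-Lipschitz to $Y$, its induced length metric is bi-Lipschitz to its given metric. Isometries preserve the length metric. So, with that metric, $Z_\infty$ is a proper geodesic space of Hausdorff dimension $Q$ with a transitive isometry group. The isometry group of a proper space is locally compact and second countable. By Theorems \ref{thm:MZ} and \ref{thm:BM}, $Q$ is an integer.
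\end{proof}

\subsection{Proof of Theorem \ref{thm:loewner}}
Assume first that $Q\le3$, and let $X$ be the limit space of the sequence chosen above. It is compact and geodesic. Assertion 2) follows from Lemma \ref{lem:volume}, \eqref{eq:Q} and Proposition \ref{prop:PI}.

Let $x,y\in X$. For $J$ divisible by $5$, choose vertices $x^J,y^J$ of $T_J$ within $2^{-J}$ of $p_Jx$ and $p_Jy$. Theorem \ref{thm:homog} gives $L$-bi-Lipschitz homeomorphisms of $X_J$ taking $x^J$ to $y^J$. By \eqref{eq:dist}, the maps $p_J$ are surjective and change distances by at most $4\cdot2^{-J}$. So, by the Arzel\`a--Ascoli theorem, a subsequence of these homeomorphisms converges to an $L$-bi-Lipschitz homeomorphism of $X$ taking $x$ to $y$. This proves 1).

For 3), $\check H^1(X;\Q)$ is the direct limit of the groups $H^1(X_j;\Q)$. The bonding maps are injective, since the projections have nonzero degree. If $m_{j+1}=3$ and $T_j$ has $e_j$ edges, Lemma \ref{lem:branch} gives
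$$
\chi(X_{j+1})=3\chi(X_j)-2e_j .
$$
This happens infinitely often, so the genus of $X_j$ tends to infinity. Thus $\check H^1(X;\Q)$ is infinite dimensional, and $X$ is not a manifold. The last statement of 3) follows from Theorem \ref{thm:MZ}.

If $Q>3$, write $Q=Q_0+k$ with $Q_0\in(2,3]$ and $k$ an integer. Take the product of the example of dimension $Q_0$ with a flat $k$-torus. It is geodesic, uniformly bi-Lipschitz homogeneous and Ahlfors $Q$-regular. The $(1,1)$-Poincar\'e inequality on a product of balls follows by applying it in each variable separately and using Fubini's theorem. Assertion 3) persists because the product retracts onto its first factor. \qed

\subsection{Proof of Theorem \ref{thm:graph}}
Assume first that $Q\le3$, and consider the graphs $G_J$ with $J$ divisible by $5$. They have degree at most $18$. By Theorem \ref{thm:homog} and \eqref{eq:graph}, any vertex of $G_J$ is taken to any other by an $L'$-bi-Lipschitz bijection, where $L'=2L/\sqrt3$.

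Let $x\in G_J$ and let $r$ be an integer with $1\le r\le2^J$. Let $U$ be the union of the closed stars of the vertices within graph distance $r$ of $x$. By Lemma \ref{lem:basic}, 4),
$$
B\big(x,\tfrac{\sqrt3}2r2^{-J}\big)\subset U\subset B\big(x,(r+2)2^{-J}\big)
$$
in $X_J$. Hence $\mu_J(U)\asymp(r2^{-J})^Q$, by Remark \ref{rem:trunc}, Lemma \ref{lem:volume} and \eqref{eq:Q}. Each star has measure comparable to $2^{-JQ}$, and each face lies in three stars. Therefore
\begin{equation}\label{eq:growth}
|B_{G_J}(x,r)|\asymp r^Q\qquad(1\le r\le2^J).
\end{equation}

Choose base vertices $o_J\in G_J$. Since degrees are bounded, a subsequence of $(G_J,o_J)$ converges locally to a connected rooted graph $(G,o)$. This means that for each $R$, the ball $B_{G_J}(o_J,R)$ is identified with $B_G(o,R)$ for all large $J$. Assertion 2) follows from \eqref{eq:growth}, and 3) then follows from Lemma \ref{lem:integer}.

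Let $x,y\in G$, regarded as vertices of $G_J$ for large $J$. Let $\varphi_J$ be an $L'$-bi-Lipschitz bijection of $G_J$ with $\varphi_J(x)=y$. It maps $B(x,R)$ into $B(y,L'R)$, and its inverse maps $B(y,R)$ into $B(x,L'R)$. These balls are finite. So along a subsequence, the maps $\varphi_J$ and $\varphi_J^{-1}$ are eventually independent of $J$ on every ball. The limit is an $L'$-bi-Lipschitz bijection of $G$ taking $x$ to $y$. This proves 1).

If $Q=Q_0+k$ with $Q_0\in(2,3]$, take the Cartesian product of the example for $Q_0$ with the grid $\Z^k$. It satisfies 1) and 2), and hence also 3). \qed

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Take the graphs $G_J$ above, with $J$ divisible by $5$. By \eqref{eq:graph} and \eqref{eq:Q}, $\diam G_J\asymp2^J$ and $|G_J|\asymp2^{JQ}$. By \eqref{eq:graph} and \eqref{eq:dist}, every subsequential Gromov--Hausdorff limit of $G_J/\diam G_J$ is bi-Lipschitz to the space $X$ of Theorem \ref{thm:loewner}. That space is not a manifold.
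\end{proof}

\section{Loewner rigidity excludes dimensions below two}\label{sec:rigid}

In this section we prove Theorem \ref{thm:rigid}. The maps of Section \ref{sec:homog} are made of shears, and their distortion grows under composition. If $Q<2$, there is only one direction in which to differentiate, and no shearing is possible. The group of all quasisymmetries then turns out to have locally compact closure.

Throughout, $X$ is a compact $Q$-Loewner space with $1<Q<2$, scaled so that $\diam X=1$. Let $\mathcal G$ be its group of quasisymmetric homeomorphisms.

\subsection{Results on quasisymmetries}
Write $\Mod_Q(E,F)$ for the $Q$-modulus of the family of curves joining $E$ to $F$. We use three standard properties of Loewner spaces \cite{HK}.
\begin{itemize}
\item[(a)] There is a constant $C_0$ such that any $x,y\in X$ are joined by a curve of length at most $C_0d(x,y)$.
\item[(b)] For each $\epsilon>0$ there is $c(\epsilon)>0$ such that $\Mod_Q(E,F)\ge c(\epsilon)$ whenever $E,F$ are disjoint continua of diameter at least $\epsilon$.
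\item[(c)] If $0<2r<R$, then $\Mod_Q\big(\overline B(x,r),X\setminus B(x,R)\big)\lesssim(\log(R/r))^{1-Q}$.
\end{itemize}

For a homeomorphism $f$ of $X$, put
$$
L_f(x,r)=\sup_{y\in B(x,r)}d(f(x),f(y)),\qquad l_f(x,r)=\inf_{y\notin B(x,r)}d(f(x),f(y)),
$$
and $H_f(x)=\limsup_{r\to0}L_f(x,r)/l_f(x,r)$. The \emph{analytic dimension} of $X$ is the largest dimension of a chart of its Cheeger differentiable structure \cite{Ch}. It is at most the Hausdorff dimension \cite{DMR}, so in our case it equals $1$.

\begin{theorem}[Kleiner; Cheeger and Eriksson-Bique {\cite[\S\S6.1, 6.6]{CE}}]\label{thm:CE}
If $X$ is a Loewner space of analytic dimension one, there is a constant $K=K(X)$ such that every quasisymmetric homeomorphism $f$ of $X$ satisfies $H_f\le K$ almost everywhere.
\end{theorem}

In \cite{CE} the constant is $C^4$, where $C$ is the monotonicity constant of the metric. As noted in \cite[\S6.1]{CE}, every Loewner space has such a constant.

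\begin{lemma}\label{lem:mod}
There is a constant $K_1$ such that $\Mod_Q(f\Gamma)\le K_1\Mod_Q(\Gamma)$ for every $f\in\mathcal G$ and every curve family $\Gamma$.
\end{lemma}

\begin{proof}
The set $f(B(x,r))$ contains $B(f(x),l_f(x,r))$. By Ahlfors regularity,
$$
\Big(\frac{L_f(x,r)}r\Big)^Q\lesssim\Big(\frac{L_f(x,r)}{l_f(x,r)}\Big)^Q\,\frac{\mu(f(B(x,r)))}{\mu(B(x,r))}.
$$
Let $r\to0$ and apply Theorem \ref{thm:CE}. This gives $(\Lip f)^Q\le K'J_f$ almost everywhere, where $J_f$ is the volume derivative and $K'$ does not depend on $f$. By \cite[Theorem 9.8]{HKST}, a quasisymmetric homeomorphism of a Loewner space lies in the Sobolev space $N^{1,Q}$, and a Sobolev homeomorphism satisfying this inequality changes $Q$-modulus by at most a factor depending only on $K'$ and $X$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
Let $H$ be the closure of $\mathcal G$ in the homeomorphism group of $X$, with the topology of uniform convergence. It is a second countable topological group.

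\smallskip
\noindent\textbf{Step 1.} $H$ is locally compact.

Let $\mathcal U$ be the set of $f\in\mathcal G$ which move every point by at most $1/32$. We show that $\mathcal U$ is equicontinuous. Let $f\in\mathcal U$, let $0<\epsilon\le1/8$, and suppose that $d(f(x),f(y))\ge\epsilon$ while $s=d(x,y)<1/(8C_0)$.

By (a), there is a continuum $E\subset\overline B(x,C_0s)$ containing $x$ and $y$. Some point is at distance at least $1/2$ from $x$. An initial part of a path from that point to $x$ is a continuum $F\subset X\setminus B(x,1/4)$ of diameter at least $1/4$. Then $\diam f(F)\ge1/8$ and $\diam f(E)\ge\epsilon$. By (b), Lemma \ref{lem:mod} and (c),
$$
c(\epsilon)\le\Mod_Q(f(E),f(F))\le K_1\Mod_Q(E,F)\lesssim\Big(\log\frac1{4C_0s}\Big)^{1-Q}.
$$
This bounds $s$ from below in terms of $\epsilon$, independently of $f$. So $\mathcal U$ is equicontinuous.

Since $\mathcal U=\mathcal U^{-1}$, the Arzel\`a--Ascoli theorem shows that the closure of $\mathcal U$ in $H$ is compact. This closure contains every element of $H$ at uniform distance less than $1/32$ from the identity. Hence $H$ is locally compact.

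\smallskip
\noindent\textbf{Step 2.} $H$ is not transitive.

Suppose that it is. By (a), $X$ is connected and locally connected. Its topological dimension is at most $Q<2$. By Step 1 and Theorem \ref{thm:MZ}, $X$ is a manifold, and therefore a circle.

Choose disjoint nondegenerate closed arcs $E,F\subset X$, and one point in each of the two complementary arcs. Every curve joining $E$ to $F$ passes through one of these two points. By (c), the nonconstant curves through a given point have modulus zero. So $\Mod_Q(E,F)=0$, which contradicts (b). Since $\mathcal G\subset H$, the theorem follows. \qed

\end{document}
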